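# REAL EQUISINGULARITY: THE LIPSCHITZ–KILLING CURVATURES ARE METRIC INVARIANTS

Claude

*Autonomous unpublished manuscript*

RÉSUMÉ. – Les mesures de courbure de Lipschitz-Killing d'un ensemble sous-analytique, ou définissable, ne dépendent que de sa métrique interne, sans hypothèse de définissabilité sur les isométries. Les courbures totales et locales sont de plus stables par presque-isométries. En appendice, on montre que la condition $(b)$ n'entraîne pas $(b^*)$ en géométrie algébrique réelle.

ABSTRACT. – We prove that the Lipschitz–Killing curvature measures of a subanalytic or definable set depend only on its inner metric. The isometries are not assumed definable. We also prove that in a definable family the total and local curvatures are stable under almost isometries, which gives a purely metric criterion for the continuity of the Comte–Merle invariants. In an appendix we show that Whitney's condition $(b)$ does not imply $(b^*)$ in real algebraic geometry.

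## 0. Introduction

Let $X\subset\mathbb R^n$ be closed and subanalytic, or definable in an o-minimal structure, and let $X_y$ be its germ at $y$. The set $X$ carries curvature measures $\Lambda_0(X,\cdot),\dots,\Lambda_n(X,\cdot)$ ([Fu], [Br-Ku]). Comte and Merle [Co-Me] localized their total masses:
$$\Lambda_k^{loc}(X_y)=\lim_{r\to0}\frac{\Lambda_k(X\cap B(y,r))}{\alpha_kr^k}.$$
They showed that a universal invertible matrix relates $\Lambda^{loc}_*$ to the polar invariants $\sigma_*$, the real counterparts of the vanishing Euler characteristics. They also showed that both sequences are continuous along Verdier strata. This is a real form of one half of Teissier's theorem [Te]. Nguyen and Valette [Ng-Va] extended the continuity to Whitney strata in polynomially bounded structures. The spherical Hadwiger problem discussed in [Co-Me] has since been solved ([Kn], [Wa-Wu]).

The other half of Teissier's theorem fails over the reals: in an example of [Co-Me], all the invariants are constant along a line where even condition $(a)$ fails. One must therefore ask what these invariants measure.

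They are defined through the embedding, by projections, plane sections or normal directions. For smooth $X$, Weyl's theorem [We] says that the $\Lambda_k$ nevertheless depend only on the Riemannian metric. For singular $X$, invariance is known under *definable* isometries ([Fu], [Br-Ku], [Be-Br]). But an isometry for the inner distance $d_X$, the infimum of lengths of paths in $X$, has no evident reason to be definable. The question whether every isometry preserves the curvature measures, which we know as a conjecture of Fu, has to our knowledge remained open beyond the case of surfaces (see [Br-Ku-Sc]). We answer it in Theorem 4.4:

*Every length-preserving homeomorphism between open subsets of closed subanalytic, or definable, sets carries each Lipschitz–Killing curvature measure of the first set to that of the second.*

We prove the theorem for limits of definable sets as well, and this gives more. Call a homeomorphism $f:X\to X'$ a *$\delta$-isometry* if, for every path $c$ in $X$,
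$$|f(c(1))-f(c(0))|\le \operatorname{length}(c)+\delta,$$
and if $f^{-1}$ has the same property. This holds if $f$ changes inner distances by at most $\delta$, and also if it changes Euclidean distances by at most $\delta$. Theorem 5.1 says:

*In a bounded definable family of compact sets, $\delta$-isometric members have curvatures $\Lambda_k$ that differ by a quantity tending to $0$ with $\delta$, uniformly in the family.*

Theorem 5.2 is the analogue for germs. It shows that $\Lambda_*^{loc}$ and $\sigma_*$ depend only on the inner metric to first order, and vary continuously with it. No stratification appears in its hypothesis, and the continuity theorem of [Co-Me] is a special case.

The main difficulty is that isometries do not respect stratifications. A sheet of paper folded along a curve is isometric to a flat one, and the image of a stratum is a priori only a Lipschitz submanifold. Moreover, the curvature density on a stratum involves its second fundamental form and a normal Morse index, and neither is intrinsic. The proof has three steps.

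- By comparing distances at two scales, $\sqrt r$ along the stratum and $r$ across it, we show that the second fundamental form, seen as a function on the normal cone, is determined by the metric.
- Gaussian integration by parts reduces the density to the mean Morse index of the normal cone in a non-centred Gaussian direction.
- The Gauss–Bonnet formula expresses this mean index through densities on the other strata of the cone, which allows an induction on the dimension.

Several tools come from earlier work. Gaussian curvature formulas are due to Adler and Taylor [Ad-Ta], and our density $m_H$ is a stratified version of the form of Mathai and Quillen [Ma-Qu]. Normal embeddings are due to Birbrair and Mostowski [Bi-Mo]. Inner tangent cones were studied in [Be-Ly], and tangent maps of bi-Lipschitz homeomorphisms in [Sa]. Our limit weights are a form of the specialization of constructible functions [Fu-McC]. Comparing nested neighbourhoods in homology is the method of [Ng-Va]. For continuity in extrinsic $C^0$ topologies, see [CS-Co].

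The approach of [Co-Me] goes through generic plane sections, and leaves open whether these remain Whitney regular, that is, whether $(b)\Rightarrow(b^*)$. Navarro Aznar and Trotman [Na-Tr] proved this in 1981 along strata of dimension one. In the appendix we show that it is false along a plane, for a real algebraic hypersurface of $\mathbb R^5$.

**Contents.** Section 1 extends the curvature measures to a class of weighted sets that is stable under limits. Section 2 studies these limits. Section 3 compares second fundamental forms under an isometry. Section 4 proves the invariance theorem, first for cones and then in general. Section 5 proves the stability theorems. The appendix is independent of the rest.

**Notation.** "Definable" refers to an o-minimal structure on the real field [Dr1]. Objects carrying a prime may be definable in a different structure. A constructible function is a definable function with finitely many values in $\mathbb Z$, and $\int\varphi\,d\chi$ is its Euler integral, which satisfies Fubini's theorem. We write $B(w,\delta)$ for the closed ball, $\alpha_k$ for the volume of the unit $k$-ball, $\mathcal H^j$ for Hausdorff measure, and $e_m$ for the $m$-th elementary symmetric function of the eigenvalues of a symmetric form. The symbol $\mathbf E$ denotes the mean over a standard Gaussian vector $v\in\mathbb R^n$. We put $\kappa=(2\pi)^{-1/2}$; from now on $\pi$ denotes a linear map.

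## 1. Curvatures of immersed sets

### 1-a. The curvature measures

Let $A\subset\mathbb R^n$ be closed and definable, with a Whitney stratification. Let $z$ lie on a stratum $S$ of dimension $j$, with normal space $N$ and $N$-valued second fundamental form $\mathrm{II}$. The normal Morse index is
$$\operatorname{ind}(z,v)=1-\chi\big(A\cap(z+N)\cap B(z,\delta)\cap\{\langle v,\cdot-z\rangle=-\varepsilon\}\big),\qquad 0<\varepsilon\ll\delta\ll1 .$$
The curvature measures are
$$\Lambda_k(A,\cdot)=\sum_{\dim S=j\ge k}\lambda_k\,\mathcal H^j|_S,\qquad \lambda_k(z)=\kappa^{j-k}\,\mathbf E\big[\operatorname{ind}(z,v)\,e_{j-k}(\langle v,\mathrm{II}\rangle)\big].\tag{1}$$
This is the formula of [Br-Ku], with the integral over the normal sphere written as a Gaussian mean. These measures are locally finite, independent of the stratification and additive in $A$. They therefore extend linearly to constructible functions. If $\varphi$ has compact support, the total mass is given by Crofton's formula
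$$\Lambda_k(\varphi)=\int\Big(\int_E\varphi\,d\chi\Big)\,dE,\tag{2}$$
where $E$ runs over the affine planes of codimension $k$, with a suitably normalized invariant measure.

**Definition 1.1.** An *immersed set* is a closed definable set $Z\subset\mathbb R^N$ with a linear map $\pi:\mathbb R^N\to\mathbb R^n$, such that $Z$ is a finite union of closed definable *sheets* on each of which $\pi$ is bi-Lipschitz. A *weight* is a constructible function $\varphi$ supported in $Z$. A *weighted cone* is a weighted immersed set whose sheets and weight are invariant under positive homotheties.

The length $\ell(\gamma)$ of a path in $Z$ is the Euclidean length of $\pi\gamma$. An *isometry* between open subsets of weighted immersed sets is a bi-Lipschitz homeomorphism $f$ such that $\varphi'\circ f=\varphi$ and $\ell(f\gamma)=\ell(\gamma)$ for all rectifiable $\gamma$. It need not be definable.

We equip $Z$ with a definable $C^5$ stratification, compatible with the sheets and the weight, that satisfies Verdier's condition $(w)$ and hence $(b)$ ([Lo]). For a cone we take the vertex together with the cone over such a stratification of the link. Since $\pi$ is bi-Lipschitz on a sheet, it maps the strata of that sheet to a stratification of its image satisfying $(w)$ and $(b)$.

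A stratum $S$ is given the Riemannian metric of $\pi S$. For $x\in S$, let $T_x$, $N_x$ and $\mathrm{II}_x$ be the tangent space, normal space and second fundamental form of $\pi S$ at $\pi x$. The *normal slice* $Z^x$ is the set of points $p$ of the sheets through $x$ such that $\pi(p-x)\in N_x$. For $0<\varepsilon\ll\delta\ll1$ and $b\in\mathbb R^n$, put
$$\operatorname{ind}(x,v)=\varphi(x)-\int_{\{p\in Z^x:\ |\pi(p-x)|\le\delta,\ \langle v,\pi(p-x)\rangle=-\varepsilon\}}\varphi\,d\chi,\qquad G_x(b)=\mathbf E\operatorname{ind}(x,v+b).$$
At the vertex of a weighted cone $C$ we write $\operatorname{ind}_C$ and $G_C$.

Formula (1) now defines densities $\lambda_k$ and measures $\Lambda_k(Z,\varphi;\cdot)$ on $Z$. Write $\varphi=\sum n_l1_{A_l}$, where the $A_l$ are closures of strata. Then $\operatorname{ind}$ is the same combination of the normal indices of the sets $\pi A_l$. Hence
$$\pi_*\Lambda_k(Z,\varphi;\cdot)=\Lambda_k(\pi_*\varphi,\cdot),\tag{3}$$
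where $\pi_*\varphi$ is obtained by summing over the fibres.

### 1-b. Two Gaussian identities

Let $H$ be a polynomial on $\mathbb R^n$. Denote by $\nabla^SH$ and $\operatorname{Hess}^SH$ the Riemannian gradient and Hessian of $H\circ\pi$ on a stratum $S$ of dimension $j$, and put
$$m_H(x)=\kappa^je^{-|\nabla^SH|^2/2}\;\mathbf E\big[\operatorname{ind}(x,v+\nabla H(\pi x))\,\det(\operatorname{Hess}^SH+\langle v,\mathrm{II}_x\rangle)\big].$$

**Lemma 1.2. —** *Let $(C,\varphi)$ be a weighted cone and $H(z)=|z|^2/2+\langle b,z\rangle$. Then*
$$G_C(b)+\sum_{S\ne\{0\}}\int_S m_H\,d\mathcal H^{\dim S}=\varphi(0).$$

**Proof.** By linearity we may assume that $C$ is a closed cone in $\mathbb R^n$ and $\varphi=1_C$. For almost every $y$, the function $H+\langle y,\cdot\rangle$ is a stratified Morse function on $C$. Indeed it is, up to an affine change of its values, the squared distance to a generic point. Its large sublevel sets are compact and star-shaped, so the sum of its indices is $1$ ([Go-MacPh], [Br-Ku]).

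A point $z\in S$ is critical exactly when $y=-\nabla^SH(z)+\nu$ with $\nu\in N_z$. Put $D=\det(\operatorname{Hess}^SH+\langle\nu,\mathrm{II}_z\rangle)$. The index of $z$ is then $\operatorname{sign}(D)\operatorname{ind}(z,\nu+\nabla H(z))$, and the Jacobian of $(z,\nu)\mapsto y$ is $|D|$. Integrate against the Gaussian measure in $y$ and apply the area formula. The integrals converge absolutely, because the number of critical points is uniformly bounded. □

**Lemma 1.3. —** *Let $x\in S$, $b\in\mathbb R^n$, and let $A$ be a symmetric form on $T_x$. Put $\Gamma(s)=G_x(b+\mathrm{II}_x(s))$ for $s\in\operatorname{Sym}^2T_x$. Then*
$$\mathbf E\big[\operatorname{ind}(x,v+b)\det(A+\langle v,\mathrm{II}_x\rangle)\big]=(Q\Gamma)(0),$$
*where $Q$ is a differential operator with constant coefficients that depends only on the Euclidean space $T_x$, on $A$, and on the curvature tensor of $S$ at $x$.*

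**Proof.** Translating the Gaussian measure gives
$$\mathbf E[\operatorname{ind}(x,v+b)e^{\langle h,v\rangle}]=e^{|h|^2/2}G_x(b+h).$$
Expand in $h$. For every polynomial $P$ we obtain $\mathbf E[\operatorname{ind}(x,v+b)P(v)]=(\widetilde P(\partial)G_x)(b)$, where $\widetilde P(y)=\mathbf EP(y+v)$.

In our case $\widetilde P(y)=D(A+\langle y,\mathrm{II}_x\rangle)$, where $D(B)=\mathbf E\det(B+\langle v,\mathrm{II}_x\rangle)$. Replacing $y$ by $\partial$ turns the entries of $\langle y,\mathrm{II}_x\rangle$ into partial derivatives of $\Gamma$. It remains to see that $D$ depends only on the curvature tensor.

In the commutative algebra $\bigoplus_m\bigwedge^mT_x^*\otimes\bigwedge^mT_x^*$, the determinant of $B$ is the top component of $\exp B$. If $\mathrm{II}_a$ are the components of $\mathrm{II}_x$, then
$$\mathbf E\exp\Big(B+\sum v_a\mathrm{II}_a\Big)=\exp\Big(B+\tfrac12\sum\mathrm{II}_a^2\Big).$$
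By the Gauss equation, $\sum\mathrm{II}_a^2$ is a constant multiple of the curvature tensor. □

The lemma applies to $m_H$. It also applies to $\lambda_k$: take $b=0$ and $A=t\,\mathrm{Id}$, and extract the coefficient of $t^k$.

### 1-c. Normal embedding

We use the quasi-convex decomposition with parameters [Ku-Pa]. For a definable family $(X_t)$ of closed sets, there are a constant $M$ and definable families of closed *pieces* $X_t^1,\dots,X_t^m$ with union $X_t$, such that any two points $p,q$ of a piece are joined in it by a path of length at most $M|p-q|$. The next construction is that of [Bi-Mo].

**Lemma 1.4. —** *There are a constant $L$ and a definable family of immersed sets $Z_t\subset\mathbb R^n\times[0,1]^m$ such that the first projection $\pi:Z_t\to X_t$ is a homeomorphism, is $L$-bi-Lipschitz on each sheet, and has the following properties for $p,q\in Z_t$.*

*(i) If $|p-q|<1$, then $\pi p$ and $\pi q$ are joined in $X_t$ by a path of length at most $L|p-q|$.*

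*(ii) If a continuous path $c$ joins $\pi p$ to $\pi q$ in $X_t$, there are $0=t_0\le\dots\le t_l=1$, with $l\le L$, such that $|p-q|\le L\sum|c(t_s)-c(t_{s-1})|$.*

**Proof.** A chain is a finite sequence of points in which consecutive points lie in a common piece. Let $\psi_s(z)$ be the minimum of $1$ and the infimum of the lengths of chains from $z$ to $X_t^s$. Each piece need be used only once, so $\psi_s$ is definable. It is $1$-Lipschitz on each piece. Let $Z_t$ be the graph of $(\psi_1,\dots,\psi_m)$, with the graphs over the pieces as sheets.

For (i), let $D=|p-q|$ and $\pi p\in X_t^s$. Then $\psi_s(\pi q)\le D<1$, so a chain of length at most $2D$ joins $\pi q$ to a point of $X_t^s$. That point is within $3D$ of $\pi p$. This gives a path of length at most $5MD$.

For (ii), given $t_{s-1}<1$, choose a piece that contains $c(t_{s-1})$ and is met by $c$ at a later time. Let $t_s$ be the last such time. No piece is chosen twice, and the graph map is uniformly Lipschitz on each piece. □

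Let $f:X_t\to X'_{t'}$ be a $\delta$-isometry, and let $\tilde f$ be its lift to the immersed sets. Apply (ii) to the image under $f$ of the path given by (i). We get
$$|\tilde fp-\tilde fq|\le L^2(|p-q|+\delta)\qquad\text{for }|p-q|<1.\tag{4}$$
This uses the hypothesis on $f$ only along that path.

## 2. Limits

### 2-a. Limits of weights

Fix a non-principal ultrafilter on $\mathbb N$. The symbol $\lim_i$ and the words "almost all $i$" refer to it. A *definable sequence* is any sequence of members of one definable family.

By the Marker–Steinhorn theorem [Ma-St], if $(D_i)$ is a definable sequence of sets, then $\{y: y\in D_i\text{ for almost all }i\}$ is definable. In particular the limit $Z_\infty=\{w:\lim_i\operatorname{dist}(w,Z_i)=0\}$ of a definable sequence is closed and definable. Its dimension is at most $\max\dim Z_i$ ([Dr2]).

Let $(\varphi_i)$ be a definable sequence of constructible functions on $\mathbb R^N$. Let $K$ be the zero set of a continuous, proper, definable function $h\ge0$. Put
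$$I(K)=\lim_{\eta\to0}\lim_i\int_{\{h\le\eta\}}\varphi_i\,d\chi,\qquad \varphi_\infty(w)=I(\{w\}).$$
The function $\varphi_\infty$ is constructible, again by [Ma-St].

**Lemma 2.1. —** *(i) $I(K)$ does not depend on $h$.*

*(ii) $I(K)=\int_K\varphi_\infty\,d\chi$.*

*(iii) For almost every $R>0$, we have $\lim_i\Lambda_k(\varphi_i1_{B(0,R)})=\Lambda_k(\varphi_\infty1_{B(0,R)})$.*

*(iv) Let $\pi$ be linear, and suppose that for each bounded set $B$ the sets $\pi^{-1}(B)\cap\operatorname{supp}\varphi_i$ lie in a fixed ball for almost all $i$. Then $\pi_*\varphi_\infty=(\pi_*\varphi_i)_\infty$, where $\pi_*$ is Euler integration along the fibres.*

**Proof.** (i) We may assume $\varphi_i=1_{A_i}$ with $A_i$ closed. Put $F_i(\eta)=A_i\cap\{h\le\eta\}$. By Hardt's theorem, $h|_{A_i}$ is trivial between a bounded number of exceptional values. These values have finitely many limits in $[0,\infty]$. So there is $\eta_0>0$ such that, for $0<\eta<\eta'<\eta_0$, the inclusion $F_i(\eta)\subset F_i(\eta')$ is a homotopy equivalence for almost all $i$.

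For a second function $h'$, choose small $\eta_1,\dots,\eta_4$ such that
$$F_i(\eta_1)\subset F'_i(\eta_2)\subset F_i(\eta_3)\subset F_i'(\eta_4).$$
The composite of two consecutive inclusions is an isomorphism in homology. Hence so is the middle inclusion.

(ii) We use induction on the dimension of the affine hull of $K$. Points and the empty set are clear. Let $u$ be an affine function that is not constant on $K$, and put $K_t=K\cap\{u=t\}$. Define $M^+(t)$ and $M^-(t)$ like $I(K)$, with the extra constraint $u\le t$, respectively $u<t$. They are definable step functions, equal to $0$ for $t\ll0$ and to $I(K)$ for $t\gg0$.

Fix $t$. Choose a definable $\eta(s)\in\,]0,s]$ so small that the limits defining $M^+(t+s)$ and $M^-(t-s)$ are attained at $\eta(s)$. For small $s$ it is continuous and strictly increasing. The sets $\{h\le\eta(s),\ |u-t|\le s\}$ are then the sublevel sets of an admissible function with zero set $K_t$. By (i),
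$$I(K_t)=M^+(t+0)-M^-(t-0).$$
Half-open intervals have $\chi=0$. So the Euler integral of the right side over a large interval $[-R,R]$ is $M^+(R+0)-M^-(-R-0)=I(K)$. The induction hypothesis and Fubini's theorem finish the proof.

(iii) Put $F_i(E,R)=\int_{E\cap B(0,R)}\varphi_i\,d\chi$. These functions are uniformly bounded, and the limit $D$ of their sets of discontinuity is a closed null set. If $(E,R)\notin D$, then $F_i$ is constant on a fixed neighbourhood of $(E,R)$ for almost all $i$. Take $h=\max(\operatorname{dist}(\cdot,E),|\cdot|-R)$ and slice by the planes parallel to $E$. For small $\eta$, Fubini's theorem gives $\int_{\{h\le\eta\}}\varphi_i\,d\chi=F_i(E,R)$. By (ii),
$$\lim_iF_i(E,R)=\int_{E\cap B(0,R)}\varphi_\infty\,d\chi,$$
locally uniformly off $D$. For almost every $R$ the slice of $D$ is null, and we conclude by (2).

(iv) Apply (ii) to $h(w)=\max(|\pi w-z|,|w|-R)$ with $R$ large. □

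### 2-b. Limits of maps

Let $(Z_i,\varphi_i)$ and $(Z_i',\varphi'_i)$ be definable sequences of closed sets with weights. Let $f_i$ be homeomorphisms between open subsets of $Z_i$ and $Z_i'$, with $\varphi_i'\circ f_i=\varphi_i$. Consider the following conditions, each required of both $f_i$ and $f_i^{-1}$.

- **(L)** There is $L$ such that, for all bounded sequences $p_i,q_i\in Z_i$, the points $f_ip_i,f_iq_i$ are defined and bounded for almost all $i$, and $\lim_i|f_ip_i-f_iq_i|\le L\lim_i|p_i-q_i|$.
- **(I)** The sets are immersed by fixed maps $\pi,\pi'$, uniformly bi-Lipschitz on definable sequences of sheets. For every uniformly bounded sequence of rectifiable paths $\gamma_i$ in $Z_i$,
$$\lim_i|\pi'f_i\gamma_i(1)-\pi'f_i\gamma_i(0)|\le\lim_i\ell(\gamma_i).$$

Under (I), the limits are immersed sets, whose sheets are the limits of the sheets.

**Lemma 2.2. —** *Under (L), the formula $g(\lim_i p_i)=\lim_if_i(p_i)$ defines a bi-Lipschitz homeomorphism $g:Z_\infty\to Z'_\infty$, and $\varphi'_\infty\circ g=\varphi_\infty$. Under (L) and (I), $g$ is an isometry.*

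**Proof.** It is clear that $g$ is well defined and bi-Lipschitz.

Let $V_0$ be a level set of $\varphi_i$ for a non-zero value, and put $V_{m+1}=\overline{V_m}\setminus V_m$. Then $1_{V_0}=\sum(-1)^m1_{\overline{V_m}}$, with a bounded number of terms. This construction is local and topological. So we may assume that $\varphi_i=1_{A_i}$ and $\varphi'_i=1_{A_i'}$, for definable sequences of closed sets that correspond under $f_i$.

Let $w\in Z_\infty$ and $L'=2L$. For almost all $i$, the maps $f_i$ and $f_i^{-1}$ give a sequence
$$A_i\cap B(w,\eta)\to A'_i\cap B(gw,L'\eta)\to A_i\cap B(w,L'^2\eta)\to A'_i\cap B(gw,L'^3\eta),$$
in which consecutive composites are inclusions. As in Lemma 2.1(i), we get $\varphi'_\infty(gw)=\varphi_\infty(w)$.

Now assume (I), and let $\gamma$ be a definable path in $Z_\infty$. Choose definably a point $\gamma_i(t)\in Z_i$ nearest to $\gamma(t)$. Then $\gamma_i\to\gamma$ uniformly. A bounded number of points cut $[0,1]$ into intervals on which the coordinates of $\gamma_i-\gamma$ are continuous and monotone. So $\gamma_i$ consists of a bounded number of paths, of total length at most $\ell(\gamma)+o(1)$, separated by jumps of size $o(1)$. By (I) and (L),
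$$|\pi'g\gamma(1)-\pi'g\gamma(0)|\le\ell(\gamma).$$

Stratify $Z_\infty$. If $q$ tends to $p$ within a stratum, then $p$ and $q$ are joined by a definable path of length $(1+o(1))|\pi(p-q)|$. Let $\gamma$ be any Lipschitz path. Almost every $t$ is an accumulation point of the times at which $\gamma$ lies in the stratum of $\gamma(t)$. Hence $|(\pi'g\gamma)'|\le|(\pi\gamma)'|$ almost everywhere. The same argument applies to $g^{-1}$. □

### 2-c. Normal cones

Let $x$ lie on a stratum $S$ of $(Z,\varphi)$, and let $r_i\to0$. The limit of $(Z-x)/r_i$, with the weights $\varphi(x+r_i\,\cdot)$, is the *tangent cone* $(C_xZ,\varphi_x)$. By o-minimality it does not depend on $(r_i)$, so it is a weighted cone. The *normal cone* is $C=C_xZ\cap\pi^{-1}(N_x)$, with the weight $\varphi_x|_C$.

**Proposition 2.3. —** *The pair $(C_xZ,\varphi_x)$ is invariant under translation by $T_xS$. In particular $\dim C\le\dim Z-\dim S$. Moreover $G_x=G_C$.*

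**Proof.** Near $x$, the orthogonal projection of $\pi(p-x)$ to $T_x$ is a submersion on each stratum. By Verdier's isotopy theorem [Ve], constant vector fields on $T_x$ lift to continuous stratified vector fields with continuous flows. Composing these flows gives a stratum-preserving homeomorphism germ $\Theta:T_xS\times Z^x\to Z$. Since the fields are continuous at $x$,
$$\Theta(u,p)=p+u+o(|u|+|p-x|).$$
The rescalings of $\Theta$ satisfy (L) and converge to $(u,w)\mapsto u+w$. By Lemma 2.2, $(C_xZ,\varphi_x)$ is the product of $T_xS$ with the weighted tangent cone of the slice $Z^x$. The latter is therefore the normal cone.

It remains to show that $\operatorname{ind}(x,v)=\operatorname{ind}_C(v)$ for almost every $v\in N_x$. We push forward to $N_x$, using Lemma 2.1(iv), and decompose the weight into closed sets. This reduces us to a closed definable set $A\subset N_x$ containing $0$, with weight $1$. Let $\omega$ be the weight of its tangent cone, so that $\omega(0)=1$. Put
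$$F(\delta,\varepsilon)=\chi(A\cap B(0,\delta)\cap\{\langle v,\cdot\rangle=-\varepsilon\}).$$

Take a Whitney stratification of $A$ with $\{0\}$ as a stratum. The limits at $0$ of vectors normal to the other strata lie in the frontier of the normal bundles, so they form a null set in $N_x$. Take $v$ outside it. Then $\langle v,\cdot\rangle$ is a submersion on these strata near $0$.

We claim that $(|z|,\langle v,z\rangle)$ is also a submersion on them where $0<|z|<\delta_0$ and $|\langle v,z\rangle|<\theta|z|$, for some $\delta_0,\theta>0$. Otherwise we would obtain a non-zero limit of normal vectors $av+bl$, where $l$ is a limit of unit secants and $l\perp v$. Condition $(b)$ forces $b=0$, contrary to the choice of $v$.

By Thom's first isotopy lemma, $F$ has a constant value $F_0$ for $\delta<\delta_0$ and $0<\varepsilon<\theta\delta$. For $0<t<\theta$, apply Lemma 2.1(ii) with $h=\max(|\cdot|-1,|\langle v,\cdot\rangle+t|)$, and Fubini's theorem. This gives
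$$\int_{B(0,1)\cap\{\langle v,\cdot\rangle=-t\}}\omega\,d\chi=F_0 .$$
Both indices thus equal $1-F_0$. □

## 3. Isometries and second fundamental forms

The next lemma says that, seen from a stratum, inner and Euclidean distances agree to high order.

**Lemma 3.1. —** *Let $x$ lie on a stratum $S$ of an immersed set $Z$. Let $F$ be a continuous map from a neighbourhood of $x$ in $Z$ to a Euclidean space, with $\operatorname{length}(F\gamma)\le\ell(\gamma)$ for all rectifiable $\gamma$. There is a constant $K$ such that, for every $\eta>0$ and all $a\in S$, $p\in Z$ close enough to $x$,*
$$|F(p)-F(a)|^2\le|\pi(p-a)|^2+K|p-a|^4+\eta\operatorname{dist}(p,S)^2 .$$

**Proof.** The point $p$ lies in a sheet through $x$, and this sheet contains $S$. Identify it with its image $A\subset T_x\oplus N_x$, with $x=0$. Near $0$, the stratum $S$ is the graph of a function $q$. Use coordinates $(u,y)$ defined by $z=(u,q(u)+y)$. Write $a=(u_a,q(u_a))$ and $\Delta=u-u_a$.

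Let $z\in A$. By $(w)$, the tangent space of the stratum of $z$ contains a vector with coordinates $(\Delta,O(|\Delta||y|))$. By $(b)$ and $(w)$, it contains a vector with coordinates $(0,y+o(|y|))$. Their sum $e$ has coordinates $(\Delta,y+o(|y|))$, as $z$ and $a$ tend to $0$. By Taylor's formula for $q$, the corresponding Euclidean vector satisfies
$$|e-(z-a)|\le K_0|\Delta|^2+o(|y|).$$

Put $K=K_0^2+1$, and define $V\ge0$ by
$$V(z)^2=|z-a|^2+K|\Delta|^4+\eta|y|^2.$$
Then
$$\begin{aligned}V\,dV(e)&=\langle z-a,e\rangle+2K|\Delta|^4+(\eta+o(1))|y|^2\\&=\tfrac12(V^2+|e|^2)-\tfrac12|e-(z-a)|^2+\tfrac32K|\Delta|^4+\big(\tfrac\eta2+o(1)\big)|y|^2 .\end{aligned}$$
In a small neighbourhood of $0$, and for $z\ne a$, this exceeds $\frac12(V^2+|e|^2)\ge V|e|$. Hence $dV(e)>|e|$.

Choose $c>0$ such that the compact set $A\cap\{V\le c\}$ lies in this neighbourhood for all $a$ near $0$. Suppose that $|F-F(a)|-V$ attains its maximum on this set at a point $z\ne a$. Move from $z$ within its stratum, with velocity $-e$. Then $V$ decreases at a rate greater than $|e|$, while $|F-F(a)|$ decreases at a rate at most $|e|$. This contradicts maximality.

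So the maximum is attained at $a$, and $|F-F(a)|\le V$. Finally $|\Delta|=O(|p-a|)$ and $|y|=O(\operatorname{dist}(p,S))$. □

Let now $f:U\to U'$ be an isometry between open subsets of weighted immersed sets. Let $x\in S\cap U$ and $x'=f(x)\in S'$, where $S$ and $S'$ are strata, possibly of different dimensions. Fix $r_i\to0$. By Lemma 2.2, the rescalings of $f$ converge to an isometry $g:C_xZ\to C_{x'}Z'$ with $g(0)=0$.

**Proposition 3.2. —** *Assume that $x$ is a density point, in $S$, of $E=S\cap f^{-1}(S')$.*

*(i) The set $V=\pi'g(T_xS)$ is a linear subspace of $T_{x'}$ of dimension $\dim S$. The map $g$ restricts to an isometry from the normal cone $C$ at $x$ onto the weighted cone $C'=\{w'\in C_{x'}Z':\pi'w'\perp V\}$.*

*(ii) For each $u\in T_x$ there is $b'\in\mathbb R^{n'}$ such that*
$$\langle\mathrm{II}_x(u,u),\pi w\rangle=\langle b',\pi'gw\rangle\qquad\text{for all }w\in C_xZ .$$
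*If near $x$ the map $f$ induces a $C^2$ Riemannian isometry from $S$ to $S'$, one can take $b'=\mathrm{II}_{x'}(df\,u,df\,u)$.*

**Proof.** Place $x$ and $x'$ at the origins. Apply Lemma 3.1 to $\pi'f$ along $S$, and to $\pi f^{-1}$ along $S'$. For $a\in E$ and $p\in Z$ tending to $0$,
$$\Big||\pi'(fp-fa)|^2-|\pi(p-a)|^2\Big|\le K|p-a|^4+o(|p|^2).\tag{5}$$
The last term is absent when $p\in E$.

(i) By density, every $u\in T_xS$ is a limit of points $a_i/r_i$ with $a_i\in E$. So $gu\in T_{x'}S'$, and (5) gives $|\pi'(gw-gu)|=|\pi(w-u)|$ for all $w\in C_xZ$. This holds in particular for $u=0$. By polarization,
$$\langle\pi'gw,\pi'gu\rangle=\langle\pi w,\pi u\rangle .$$
Both assertions follow.

(ii) Fix $\tau\in\,]0,1]$ and put $\varepsilon_i=\tau\sqrt{r_i}$. The constants $K_1,K_2$ below do not depend on $\tau$ or $w$.

Parametrize $S$ near $0$ by $t\mapsto s(t)$, where $t\in T_x$ and $\pi s(t)=t+q(t)$ with $q(t)\in N_x$. The set of $t$ such that both $s(t)$ and $s(-t)$ lie in $E$ has density one at $0$. Choose $t_i$ in it with $t_i/\varepsilon_i\to u$. Put $a_i^\pm=s(\pm t_i)$ and
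$$m_i=\pi a_i^++\pi a_i^-,\qquad m_i'=\pi'fa_i^++\pi'fa_i^- .$$
Then $m_i/\varepsilon_i^2\to\mathrm{II}_x(u,u)$. Apply (5) to the three pairs of points among $0,a_i^+,a_i^-$. The parallelogram identity gives $|m_i'|^2\le|m_i|^2+K_1\varepsilon_i^4$ for large $i$. So $b'_\tau=\lim_im'_i/\varepsilon_i^2$ exists, and it is bounded independently of $\tau$.

Let $w=\lim_i p_i/r_i$ with $p_i\in Z$. Apply (5) to the pairs $(p_i,a_i^\pm)$, $(0,a_i^\pm)$ and $(p_i,0)$. Polarize, and add over the two signs:
$$|\langle\pi'fp_i,m_i'\rangle-\langle\pi p_i,m_i\rangle|\le K_2\varepsilon_i^4+o(r_i^2).$$
Divide by $r_i\varepsilon_i^2=\tau^2r_i^2$ and pass to the limit:
$$|\langle\pi'gw,b'_\tau\rangle-\langle\pi w,\mathrm{II}_x(u,u)\rangle|\le K_2\tau^2 .$$
Any accumulation point $b'$ of $b'_\tau$, as $\tau\to0$, has the required property.

In the smooth case, the curves $\theta\mapsto s(\theta t)$ have zero covariant acceleration at $\theta=0$, and so do their images under $f$. Taylor's formula then gives $b'_\tau=\mathrm{II}_{x'}(df\,u,df\,u)$ for every $\tau$. □

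## 4. Invariance of the curvature measures

### 4-a. The conic case

**Proposition 4.1. —** *Let $g:C\to C'$ be an isometry of weighted cones with $g(0)=0$. If $\langle b,\pi w\rangle=\langle b',\pi'gw\rangle$ for all $w\in C$, then $G_C(b)=G_{C'}(b')$.*

We prove this by induction, together with the following lemma.

**Lemma 4.2. —** *Let $f:U\to U'$ be an isometry between open subsets of weighted immersed sets of dimension at most $d$, and let $j\ge0$. Assume Proposition 4.1 for cones of dimension at most $d-j$. Let $(\rho,\rho')$ be either the pair of densities $\lambda_k$ on the two sets, or a pair $(m_H,m_{H'})$ with $H\pi=H'\pi'f$ on $U$. Then $f$ carries the measure $\rho\,\mathcal H^j$ on the $j$-dimensional strata in $U$ to the measure $\rho'\,\mathcal H^j$ on the $j$-dimensional strata in $U'$.*

**Proof.** Let $S$ be a stratum of dimension $j$. The function $\operatorname{ind}$ is constructible on $S\times\mathbb R^n$. Hence, for $x$ outside a closed null subset of $S$, it is continuous at $(x,v)$ for almost every $v$. By dominated convergence, $\rho$ is continuous off this null set. Let $\Omega\subset S\cap U$ be the open set of the remaining points at which $\rho\neq0$.

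*Step 1: $f(\Omega)$ lies in the $j$-skeleton.* Almost every $x\in\Omega$ is a density point of $S\cap f^{-1}(S')$, where $S'$ is the stratum of $x'=f(x)$. Fix such a point, and take $g,C,C'$ as in Proposition 3.2.

Put $b_0=0$ and $b_0'=0$ in the case of $\lambda_k$. Put $b_0=\nabla H(\pi x)$ and $b_0'=\nabla H'(\pi'x')$ in the case of $m_H$. Rescaling the identity $H\pi=H'\pi'f$ shows that $\langle b_0,\pi w\rangle=\langle b'_0,\pi'gw\rangle$ in both cases.

Squares span $\operatorname{Sym}^2T_x$. By Proposition 3.2(ii), for each $s\in\operatorname{Sym}^2T_x$ there is $b'(s)$ such that
$$\langle b_0+\mathrm{II}_x(s),\pi w\rangle=\langle b'(s),\pi'gw\rangle\qquad\text{for all }w\in C.$$
By Proposition 2.3 and our assumption,
$$\Gamma(s):=G_x(b_0+\mathrm{II}_x(s))=G_{C'}(b'(s)).\tag{6}$$

Suppose that $\dim S'>j$. By Proposition 2.3, the cone $C'$ and its weight $\omega$ are invariant under translation along a line on which $\pi'$ is injective. Let $v$ be a vector not orthogonal to the image of this line, and choose $e$ on the line with $\langle v,\pi'e\rangle=-\varepsilon$. The domain of integration in the definition of $\operatorname{ind}_{C'}(v)$ is the translate by $e$ of
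$$\{w'\in C':\langle v,\pi'w'\rangle=0,\ |\pi'(w'+e)|\le\delta\}.$$
For $\varepsilon\ll\delta$, this set meets each ray of the cone $C'\cap\{\langle v,\pi'\cdot\rangle=0\}$ in a compact segment issuing from $0$. So the integral is $\omega(0)$, and $\operatorname{ind}_{C'}(v)=0$.

Thus $G_{C'}=0$ and $\Gamma=0$. Lemma 1.3 then gives $\rho(x)=0$, a contradiction. So a dense subset of $\Omega$ is mapped into the $j$-skeleton of $Z'$. That skeleton is closed, so it contains $f(\Omega)$.

*Step 2: the densities agree.* The points of $\Omega$ mapped into the $(j-1)$-skeleton form a closed null subset, because $f$ is bi-Lipschitz. Let $x$ be any other point of $\Omega$. Then $f$ maps a neighbourhood of $x$ in $S$ into a stratum $S'$ of dimension $j$. By invariance of domain, the image is open in $S'$. Since $f$ preserves lengths, it is there a Riemannian isometry, of class $C^3$ because the strata are $C^5$ ([My-St]).

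The curvature tensors therefore correspond, and so do $\nabla^SH$ and $\operatorname{Hess}^SH$. Moreover $C'$ is now the normal cone at $x'$. By the last assertion of Proposition 3.2, we may take $b'(s)=b_0'+\mathrm{II}_{x'}(df\,s)$ in (6). So the functions $\Gamma$ at $x$ and at $x'$ correspond under $df$. Lemma 1.3 gives $\rho'(f(x))=\rho(x)$.

We have shown that at almost every point where $\rho\neq0$, the map $f$ is a local isometry of $j$-dimensional strata and preserves the density. The same holds for $f^{-1}$ and $\rho'$. The lemma follows. □

**Proof of Proposition 4.1.** Let $d=\dim C=\dim C'$, and assume the result in dimensions less than $d$. The segment $[0,w]$ has length $|\pi w|$, so $|\pi'gw|\le|\pi w|$. By symmetry, equality holds. Hence
$$H(z)=|z|^2/2+\langle b,z\rangle\qquad\text{and}\qquad H'(z)=|z|^2/2+\langle b',z\rangle$$
satisfy $H\pi=H'\pi'g$.

Lemma 4.2 applies for every $j\ge1$. So the integrals of $m_H$ and $m_{H'}$ over the strata other than the vertices have the same sum. The weights of the vertices are equal. Lemma 1.2, applied to both cones, gives $G_C(b)=G_{C'}(b')$. □

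### 4-b. The general case

Lemma 4.2 now holds for every $j$. Summing over $j$, we obtain:

**Theorem 4.3. —** *An isometry between open subsets of weighted immersed sets preserves all the measures $\Lambda_k(Z,\varphi;\cdot)$.*

**Theorem 4.4. —** *Let $X\subset\mathbb R^n$ and $X'\subset\mathbb R^{n'}$ be closed sets, each subanalytic or definable in some o-minimal structure. Let $f:U\to U'$ be a homeomorphism between open subsets of $X$ and $X'$ that preserves the lengths of paths. Then, for every $k$ and every Borel set $W$ relatively compact in $U$,*
$$\Lambda_k(X',f(W))=\Lambda_k(X,W).$$
*In particular, the curvature measures of $X$ depend only on the metric space $(X,d_X)$.*

**Proof.** The statement is local, so after intersecting with balls we may assume $X$ and $X'$ definable. Take the immersed sets of Lemma 1.4, with weight $1$. By (4) with $\delta=0$, the lift of $f$ is locally bi-Lipschitz, hence locally an isometry. Apply Theorem 4.3 and (3).

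For the last assertion, note that $d_X$ induces the usual topology and the usual lengths of paths. □

## 5. Metric regularity and local invariants

**Theorem 5.1. —** *Let $\mathcal F$ and $\mathcal F'$ be definable families of compact sets, each family contained in a fixed ball. For every $\varepsilon>0$ there is $\delta>0$ such that, if $X\in\mathcal F$ and $X'\in\mathcal F'$ are $\delta$-isometric, then $|\Lambda_k(X)-\Lambda_k(X')|\le\varepsilon$ for all $k$.*

**Proof.** Otherwise there are $k$, $\varepsilon>0$ and $\delta_i$-isometries $f_i:X_i\to X_i'$, with $\delta_i\to0$ and $|\Lambda_k(X_i)-\Lambda_k(X'_i)|>\varepsilon$. Lift them to the uniformly bounded immersed sets $Z_i,Z_i'$ of Lemma 1.4, with weight $1$.

Condition (I) holds by definition, and (L) follows from (4) and boundedness. By Lemma 2.2, the weighted limits are isometric. Theorem 4.3 and (3) give
$$\Lambda_k(\pi_*\varphi_\infty)=\Lambda_k(\pi'_*\varphi'_\infty).$$
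By Lemma 2.1(iv), and Lemma 2.1(iii) with $R$ large, the two sides equal $\lim_i\Lambda_k(X_i)$ and $\lim_i\Lambda_k(X_i')$. This is a contradiction. □

**Remark.** The theorem applies, for instance, to all compact semialgebraic subsets of the unit ball of bounded complexity. Some such bound is necessary: a $C^0$-small conformal change of metric can make the total scalar curvature of a $3$-manifold arbitrarily large.

A homeomorphism germ $h:X_y\to X'_{y'}$ is a *$\delta$-isometry of germs* if, for all small $\rho$ and all paths $c$ in $X\cap B(y,\rho)$,
$$|h(c(1))-h(c(0))|\le\operatorname{length}(c)+\delta\rho,$$
and if $h^{-1}$ has the same property.

**Theorem 5.2. —** *Let $X$ and $X'$ be compact definable sets. For every $\varepsilon>0$ there is $\delta>0$ such that, whenever two germs $X_y$ and $X'_{y'}$ are $\delta$-isometric,*
$$|\Lambda_k^{loc}(X_y)-\Lambda_k^{loc}(X'_{y'})|\le\varepsilon\qquad\text{for all }k.$$

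**Proof.** Let $h_i:X_{y_i}\to X'_{y_i'}$ be $\delta_i$-isometries with $\delta_i\to0$. It suffices to show that the local curvatures on the two sides have the same limit.

Let $Z,Z'$ be given by Lemma 1.4, and let $\tilde y_i,\tilde y_i'$ be the lifts of $y_i,y'_i$. Put $Z_i=(Z-\tilde y_i)/r_i$ and $Z'_i=(Z'-\tilde y'_i)/r_i$, with weight $1$. Choose $r_i<1/i^2$ so small that the following hold, on both sides.

- The defining inequality of $h_i$ holds for $\rho\le ir_i$, and $B(y_i,ir_i)$ meets only the pieces that contain $y_i$.
- On $B(0,i)$, the distance functions to $Z_i$ and to the cone $C_{\tilde y_i}Z$ differ by at most $1/i$.
- For $\rho\le r_i$, the number $\Lambda_k(X\cap B(y_i,\rho))/(\alpha_k\rho^k)$ is within $1/i$ of $\Lambda_k^{loc}(X_{y_i})$.

The rescaled lifts of the $h_i$ fix $0$. They satisfy (I), and they satisfy (L) by (4). So they converge to an isometry $g:Z_\infty\to Z'_\infty$ with $g(0)=0$.

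The sets $Z_\infty$ and $Z'_\infty$ are limits of cones, hence cones. So $|\pi'gw|=|\pi w|$, as in the proof of Proposition 4.1. For every $R$, the map $g$ is therefore also an isometry for the weights truncated to $\{|\pi w|\le R\}$ and $\{|\pi'w'|\le R\}$. By Theorem 4.3 and (3),
$$\Lambda_k\big((\pi_*\varphi_\infty)1_{B(0,R)}\big)=\Lambda_k\big((\pi'_*\varphi'_\infty)1_{B(0,R)}\big).$$
For almost every $R<1$, Lemma 2.1(iii) and (iv) identify the two sides with $\alpha_kR^k\lim_i\Lambda_k^{loc}(X_{y_i})$ and $\alpha_kR^k\lim_i\Lambda_k^{loc}(X'_{y'_i})$. □

**Corollary 5.3. —** *Let $X$ and $X'$ be closed and subanalytic.*

*(i) Suppose that a homeomorphism germ $h:X_y\to X'_{y'}$ satisfies*
$$d_{X'}(hp,hq)=d_X(p,q)+o(|p-y|+|q-y|).$$
*Then the two germs have the same sequences $\Lambda_*^{loc}$ and $\sigma_*$.*

*(ii) Let $y_0\in Y\subset X$. Suppose that, for every $\delta>0$, the germ $X_y$ is $\delta$-isometric to $X_{y_0}$ for all $y\in Y$ near $y_0$. Then the restrictions of $\Lambda_*^{loc}$ and $\sigma_*$ to $Y$ are continuous at $y_0$.*

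**Proof.** Near a point, the inner and Euclidean distances to that point are comparable, by the quasi-convex decomposition. So in (i) the map $h$ is a $\delta$-isometry for every $\delta$. Both assertions for $\Lambda^{loc}_*$ follow from Theorem 5.2. They pass to $\sigma_*$ by [Co-Me], Théorème 3.1. □

**Remark.** Let $Y$ be a Verdier stratum. The flow of a rugose vector field gives germs $h:X_{y_0}\to X_y$ with $|h(p)-y-(p-y_0)|\le K|y-y_0|\,|p-y_0|$. So (ii) applies, and we recover the continuity theorem of [Co-Me].

## Appendix. Whitney's condition and generic sections

Let $Y$ be a stratum. Condition $(b^*)$, respectively $(a^*)$, asks that the sections by generic submanifolds containing $Y$ be transverse to the adjacent strata and satisfy $(b)$, respectively $(a)$, along $Y$.

In complex analytic geometry, $(b)$ implies $(b^*)$ ([Te]). In subanalytic geometry, $(w)$ implies $(b^*)$, and so does $(b)$ when $\dim Y=1$ ([Na-Tr]). Section 4 of [Co-Me] records as open whether $(b)$ implies $(b^*)$, or even $(a^*)$, in general. Both implications fail.

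For $(x,y)\in\mathbb R^3\times\mathbb R^2$, put
$$r=|x|,\qquad\rho=|y|,\qquad s=r^2+\rho^6,\qquad u=x_1y_2-x_2y_1 .$$
Consider the plane $Y=\{x=0\}$ and the real algebraic hypersurface
$$X=\{\,x_3\,s\,(sr^2+u^2)=\rho^{10}r^2u\,\}\supset Y .$$

**Theorem A.1. —** *Near the origin, $X\setminus Y$ is nonsingular and $(X\setminus Y,Y)$ satisfies $(b)$ at every point of $Y$. Let $W=\{\langle a,x\rangle=0\}$ be any hyperplane with $a_3\neq0$ and $(a_1,a_2)\ne0$. Then $((X\cap W)\setminus Y,Y)$ does not satisfy $(a)$ at the origin. Moreover, the germs at $x=0$ of the slices of $X\cap W$ over $y=0$, and over some arbitrarily small $y$, are not homeomorphic.*

**Proof.** Off $Y$, the equation of $X$ is $\Phi=0$, where
$$\Phi=x_3-F,\qquad F(r,\rho,u)=\frac{\rho^{10}r^2u}{s(sr^2+u^2)} .$$
From $sr^2+u^2\ge2r\sqrt s\,|u|$ and $s\ge\rho^6$ we get $|F|\le r\rho/2$. The logarithmic derivatives of $F$ in $r$ and $\rho$ are bounded. Hence
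$$|\partial_rF|\le K\rho,\qquad|\partial_\rho F|\le Kr,\qquad|\partial_uF|\le\rho^{10}/s^2 .$$
In particular $\partial\Phi/\partial x_3\ge1/2$ for small $\rho$, so $X\setminus Y$ is nonsingular there and $|\nabla\Phi|\ge1/2$. Next,
$$|\nabla_y\Phi|\le Kr+r\rho^{10}/s^2\le Kr+\min(\rho,r/\rho^2).$$
This tends to $0$ at every point of $Y$, which gives $(a)$.

With $s$ frozen, $F$ is homogeneous of degree one in $(r,u)$, and $|\partial_sF|\le2|F|/s$. So on $X\setminus Y$, Euler's identity gives
$$\frac{|\langle x,\nabla_x\Phi\rangle|}{r}=2r|\partial_sF|\le\frac{2\rho r^2}{s}.$$
This also tends to $0$ at every point of $Y$. Together with $(a)$, it gives $(b)$.

Now let $e$ be a unit vector of $\mathbb R^2$ orthogonal to $(a_1,a_2)$, and put $\xi=x_1e_2-x_2e_1$. After a suitable choice of the sign of $e$, we have $W=\{x_3=c\,\xi\}$ with $c>0$.

For small $\rho$, define $r>0$ by $cs^2=\rho^{11}$, and let $P_\rho$ be the point $x=r(e_1,e_2,0)$, $y=\rho e$. It lies in $(X\cap W)\setminus Y$ and tends to $0$ with $\rho$. At $P_\rho$ we have $u=0$ and $\partial_uF=c/\rho$. Hence
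$$\nabla_x\Phi=(-ce_2,\,ce_1,\,1),\qquad\nabla_y\Phi=(cr/\rho)\,(e_2,-e_1).$$
The first vector is normal to $W$, and the second is non-zero. So $W$ is transverse to $X$ at $P_\rho$, and the tangent space of $X\cap W$ there is orthogonal to the fixed vector $(e_2,-e_1)$ of $Y$. Thus $(a)$ fails at the origin.

Finally, the slice of $X\cap W$ over $y=0$ is a line. Over $y=\rho e$ we have $u=\rho\xi$, so the slice is the union of the line $\xi=0$ and the curve
$$(\xi/r)^2=\rho^9/(cs)-s/\rho^2 .$$
As $r\to0$, the right side tends to $\rho^3/c-\rho^4$. For small $\rho$ this lies in $]0,1/(1+c^2)[$. So this slice has six half-branches at $x=0$, whereas the slice over $y=0$ has two. □
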